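# On weights and monodromy in the local Langlands category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a weight–monodromy theorem for the Hecke operators of Fargues–Scholze, for every quasi-split $p$-adic group and every $p$. A universally locally acyclic sheaf on $\mathrm{Bun}_G$ satisfies Casselman's temperedness condition if and only if the stalks of all its Hecke translates are pure Weil–Deligne representations. Every tempered representation of an extended pure inner form extends canonically to such a sheaf. This gives its full $L$-parameter, monodromy included, and a Hecke eigensheaf. At discrete parameters we obtain a Kottwitz-type formula with Weil action and monodromy.

## 1. Introduction

In §1.1 we describe the problem and its history informally. The precise statements are in §1.2, and §1.3 outlines the proof.

### 1.1. Soft introduction

An $L$-parameter of a $p$-adic group $G$ consists of a semisimple homomorphism $\varphi$ from the Weil group and a nilpotent operator $N$, the monodromy. Fargues and Scholze [FS21] attach $\varphi$ to every irreducible representation. They do so by taking traces of the Weil action on Hecke operators, and traces do not see $N$.

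The operator $N$ is nevertheless present in the geometry, as the logarithm of the action of inertia on the cohomology of local shtuka spaces. The categorical local Langlands conjecture predicts that it is as large as possible on everything tempered. This prediction has the same form as Deligne's weight–monodromy conjecture. It is what separates the Steinberg representation from the trivial one.

Here is what we know of earlier work.

- Boyer [Boy09] and Dat [Dat07] computed the cohomology and the monodromy of the Lubin–Tate and Drinfeld towers.
- For general groups, Hansen–Kaletha–Weinstein [HKW22] compute Euler characteristics, without the Weil action.
- The eigensheaves of Anschütz–Le Bras [ALB21], Hamann [Ham22] and Castro [Cas26] have eigenvalues that admit no monodromy.
- Cotner–Feng [CF26] determine $\varphi$ on inertia for Yu's supercuspidals.
- In characteristic $p$, Gan–Harris–Sawin [GHS24] show by global methods that the semisimple parameter of a tempered representation comes from a tempered one.
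- Hansen–Mann [HM26] prove the categorical conjecture for $\mathrm{GL}_n$ under an Eisenstein compatibility, and their method applies to many classical groups.

Our starting point is the article of Gleason–Hamann–Ivanov–Lourenço–Zou [GHILZ26]. With torsion coefficients, they identify the category of Fargues–Scholze with that of Zhu [Zhu25], where monodromy is understood in depth zero. To draw conclusions about Hecke operators they need a linearity conjecture, and their conditional applications to shtuka cohomology concern unramified parameters without monodromy.

We prove the prediction directly on $\mathrm{Bun}_G$, at every depth and for every $p$. The first task is to find the right sheaves, because extension by zero does not work. For example, the compactly supported cohomology of Drinfeld's half plane has the Steinberg representation in degree 1 and the trivial representation in degree 2, and $N$ kills both.

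There are two semi-orthogonal decompositions on $\mathrm{Bun}_G$, given by $i_{b!}$ and by the exceptional functors $i_{b\sharp}$. In [GHILZ26] the second is matched with the Newton stratification of the stack of isocrystals. We splice the two according to the sign of a central exponent. The result resembles the weighted cohomology of [GHM94].

### 1.2. Technical introduction

Let $E/\mathbb Q_p$ be finite, with Weil group $W$ and residue field $\mathbb F_q$. Let $G/E$ be quasi-split and connected reductive. Put $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, fix $\Lambda\cong\mathbb C$, and let $\mathcal C=D_{\rm lis}(\mathrm{Bun}_G,\Lambda)$.

A Weil–Deligne representation is graded as $M=\bigoplus_w M_{(w)}$, where geometric Frobenius has eigenvalues of absolute value $q^{w/2}$ on $M_{(w)}$. We call $M$ *pure* if only integral $w$ occur and $N^w:M_{(w)}\to M_{(-w)}$ is bijective for all $w\ge 0$. A parameter is *pure* if it is pure in every representation of ${}^LG$. The pure Frobenius-semisimple parameters are the usual tempered ones.

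For $b\in B(G)$ let $\nu_b$ be the Harder–Narasimhan slope. For an irreducible representation $\sigma$ of $G_b(E)$, let $e(\sigma)$ be the real exponent of its central character, and put $t(\sigma)=\langle e(\sigma),\nu_b\rangle$. Stalks and costalks are renormalized throughout.

**Definition 1.2.1.** A universally locally acyclic (ULA) sheaf $X\in\mathcal C$ is *tempered* if the following hold for all $b$.

1. The centre of $G(E)$ acts by unitary characters on the constituents of $i_b^*X$ and $i_b^!X$.
2. Every constituent $\sigma$ of $i_b^*X$ has $t(\sigma)\ge0$.
3. Every constituent $\sigma$ of $i_b^!X$ is tempered or has $t(\sigma)<0$.

By Proposition 5.1.3, this is Casselman's condition on all geometric constant terms of $X$. Our main theorem is the following.

**Theorem 1.2.2.** *A ULA sheaf $X$ is tempered if and only if $H^n(i_b^*T_VX)^K$ is pure for all $V\in\mathrm{Rep}({}^LG)$, all $b$ and $n$, and all compact open $K\subset G_b(E)$.*

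Tempered sheaves are plentiful.

**Theorem 1.2.3.** *Let $b$ be basic, and let $\pi$ be an irreducible tempered representation of $G_b(E)$ with Fargues–Scholze parameter $\varphi_\pi$.*

1. *There is a universal map from $i_{b!}\pi$ to a tempered ULA sheaf $\Xi_\pi$, and $i_b^*\Xi_\pi=\pi$.*
2. *There is a pure parameter $\phi_\pi=(\varphi_\pi,N)$, unique up to conjugacy.*
3. *There is a Hecke eigensheaf $\mathcal F$ with $\mathrm{RHom}(\pi,i_b^*\mathcal F)\neq0$ whose eigenvalue has Frobenius-semisimplification $\phi_\pi$.*

**Theorem 1.2.4.** *Let $\phi=(\varphi,N)$ be a pure discrete parameter with centralizer $S_\phi$. Let $\Pi_\phi$ be the set of irreducible tempered representations of the groups $G_b(E)$, $b$ basic, with Fargues–Scholze parameter $\varphi$.*

1. *All members of $\Pi_\phi$ are square-integrable.*
2. *There are finite-dimensional representations $\delta_{\pi,\pi'}$ of $S_\phi$ and $W$-equivariant isomorphisms*
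$$T_V\,\Xi_\pi\simeq\bigoplus_{\pi'\in\Pi_\phi}\Xi_{\pi'}\boxtimes\mathrm{Hom}_{S_\phi}(\delta_{\pi,\pi'},V\circ\phi)\qquad(\pi\in\Pi_\phi).$$
3. *The sum $\bigoplus_{\pi'}\Xi_{\pi'}\otimes\delta_{\pi,\pi'}^*$ is a Hecke eigensheaf with eigenvalue $\phi$.*

This is the shape predicted by Kottwitz and Fargues [Far16]. Some parts of their conjectures are not proved here. We do not show that $\Pi_\phi$ is nonempty, that $\delta_{\pi,\pi'}$ is irreducible, that $\Xi_\pi$ is perverse, or that every square-integrable $\pi$ has discrete $\phi_\pi$. The linearity conjecture of [GHILZ26] is neither used nor proved.

### 1.3. Why are tempered sheaves pure?

By induction on Levi subgroups, it is enough to treat the tempered sheaves orthogonal to unitary Eisenstein series. Modulo the centre, these form a semisimple category (§5).

Besides $N$, Hecke operators carry a Lefschetz operator $L$ of degree 2. It commutes with other Hecke operators only up to a term supported where two legs collide (§3). In a semisimple category, this forces $(\varphi,N,L)$ to have finite stabilizer in the adjoint group (§6).

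That is not yet enough, since the constant sheaf is also rigid and has $N=0$. Let $\Theta$ be the lowest weight summand of a suitable Hecke operator. We find that $\Theta\Xi_\pi\simeq\Xi_\pi[2m]$ with $m\geq 0$, and that $m=0$ exactly when $N$ is pure. Powers of $\Theta$ push the non-tempered Eisenstein series off to infinity in $\mathrm{Bun}_G$. So $m>0$ would give shtuka cohomology in arbitrarily negative degrees. We exclude this by an Artin vanishing theorem (§4).

## Notation

1. $\check G$ is the adjoint group of $\hat G$, and $\mathfrak g=\mathrm{Lie}\,\check G$. A representation of ${}^LG$ is of *adjoint type* if $Z(\hat G)$ acts trivially. For a parameter $y$ we write $V_y=V\circ y$.
2. For a parabolic $P$ with Levi $M$, let $A_M$ be the split centre of $M$ and $\mathfrak a_M=X_*(A_M)_{\mathbb R}$. Let $\mathfrak a_P^+$ be the open chamber of $P$, so that $\mathfrak a_G^+=\mathfrak a_G$. Exponents lie in $\mathfrak a_M^*$, and $\delta_P$ has exponent $2\rho_P$.
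3. Slopes are Harder–Narasimhan slopes, the negatives of Newton points. We fix a Weyl-invariant Euclidean norm on them.
4. The functors $i_{b\sharp}\dashv i_b^*$ and $i_{b!}\dashv i_b^!$ are renormalized as in [Han23] and [GHILZ26, §8].
5. "Built from" means "in the thick subcategory generated by".

# Part I. Formalism and generalities

## 2. Parameters and Eisenstein series

**Soft preamble.** Purity is a condition on supports in the space of parameters, and it passes through Eisenstein series.

**Technical preamble.** §2.1 lists the results we quote. §2.2 introduces $\Theta$. §2.3 compares Hecke and Eisenstein functors.

### 2.1. Recollections

We use the six operations with $\Lambda$-coefficients as in [Man22] and [HM26]. An object of $\mathcal C$ is *finite* if it has finitely many nonzero stalks, each with total cohomology of finite length. Equivalently, it is compact and ULA.

**Theorem 2.1.1** ([FS21, §VII.7, Ch. IX, §X.1]; see also [Han23], [HM26]).

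1. *The objects $i_{b\sharp}\,\text{c-Ind}_K\Lambda$ are compact generators of $\mathcal C$. The functors $i_{b!}$ and $i_{b\sharp}$ preserve compactness and send finite length representations to finite objects. The cone of $i_{b\sharp}\sigma\to i_{b!}\sigma$ is supported on the strata $b'<b$.*
2. *$T_V$ preserves compact objects and ULA objects, and $T_{V^*}$ is its left and right adjoint.*
3. *The category of finite objects is a direct sum of Hecke-stable categories $\mathcal C_\varphi$, indexed by semisimple parameters. Both $i_{b!}\sigma$ and $i_{b\sharp}\sigma$ lie in $\mathcal C_{\varphi_\sigma}$. The parameter determines the central character.*
4. *For $A$ compact, $R(A,X):=\mathrm{Ext}^*(A,T_{\mathcal O(\hat G)}X)$ is a graded $\hat G$-equivariant module over the functions on $Z^1=Z^1(W,\hat G)$. We have $\mathrm{Ext}^*(A,T_VX)=(V\otimes R(A,X))^{\hat G}$, with $W$ acting through the universal parameter.*

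Consider $\mathrm{Bun}_M\xleftarrow{\mathfrak q}\mathrm{Bun}_P\xrightarrow{\mathfrak p}\mathrm{Bun}_G$. On the components of slope $\nu\in\mathfrak a_M$, put
$$\mathrm{Eis}_PA=\mathfrak p_!\mathfrak q^*(A\otimes\delta_P^{1/2})[-2\rho_P(\nu)].$$
Let $\mathrm{CT}_P$ be the right adjoint.

**Theorem 2.1.2** ([HHS24], in particular Corollary 2.2.5, and [HI24]; for our coefficients see [Tak24], [HM26]). *The functors $\mathrm{Eis}_P$ are transitive, preserve finite objects, and are compatible with semisimple parameters. Let $\sigma$ be a representation on a basic stratum of $\mathrm{Bun}_M$ of slope $\nu$, with image $b\in B(G)$. Then $\mathrm{Eis}_P\sigma$ is*

- *$i_{b!}\sigma$ if $\nu\in\mathfrak a_P^+$;*
- *$i_{b\sharp}\sigma$ if $-\nu\in\mathfrak a_P^+$;*
- *$i_{b!}$ of the normalized parabolic induction of $\sigma$ if $\nu\in\mathfrak a_G$.*

**Theorem 2.1.3.** *Let $H$ be a connected reductive group over $E$.*

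1. *If $e(\sigma)$ is positive somewhere on $\mathfrak a_P^+$ and $\tau$ is tempered, then $\mathrm{RHom}(i_P^H\sigma,\tau)=0$.*
2. *Every finite length complex $Y$ lies in a triangle $Y'\to Y\to Y''$, where $Y'$ is built from non-tempered standard modules and $Y''$ has tempered cohomology.*
3. *Let $\pi$ be square-integrable. There are no Exts in either direction between $\pi$ and any other irreducible tempered representation. Cup product identifies $\mathrm{Ext}^*(\pi,\pi)$ with $\bigwedge^*H^1(H(E),\Lambda)$.*

Part (1) is Casselman's criterion together with second adjointness. Part (2) follows from (1) and the Langlands classification; see [Ren10]. Part (3) is due to Meyer [Mey06] and Opdam–Solleveld [OS13]. By (1) and (2), each of the two classes in (2) is the orthogonal of the other.

One sign will matter. If $V$ is an irreducible representation of ${}^LM$, then $T_V$ raises the slopes of the components of $\mathrm{Bun}_M$ by some $\chi_V\in\mathfrak a_M$. For the positive unramified character $|e|$ of exponent $e$, we have
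$$T_V(A\otimes|e|)\simeq T_V(A)\otimes|e|\otimes\Lambda(e(\chi_V)).\tag{2.1}$$

This reduces to $\mathbb G_m$. On $\mathrm{Pic}^1$, the local system $|\cdot|$ is $H^2_c$ of the Banach–Colmez space of sections. For $\mathcal O(x)$, that space is an $E$-torsor over an affine line over the untilt $x$. Hence $|\cdot|$ pulls back to $\Lambda(-1)$ along $x\mapsto\mathcal O(x)$. The degree-raising Hecke operator evaluates a sheaf at $\mathscr L(-x)$, which gives (2.1).

By compatibility with central characters, it follows that
$$\text{the average weight of }V_\varphi\text{ is }-2e(\chi_V)\text{ if }\mathcal C_{M,\varphi}\text{ has central exponent }e.\tag{2.2}$$

### 2.2. Purity and the functor $\Theta$

Fix a semisimple $\varphi$. Let $h\in\mathrm{Lie}\,\hat G$ be the element acting by $w$ on every $V_{(w)}$. It commutes with $\varphi(W)$. We call $\varphi$ *unitary* if $h$ lies in the derived algebra, that is, if $\mathcal C_\varphi$ has central exponent zero. Put
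$$\mathfrak v_j=H^0(W,\mathfrak g_\varphi(j))\subset\mathfrak g_{(2j)}.$$

Monodromy operators lie in $\mathfrak v_{-1}$. A parameter $y$ above $\varphi$ is pure exactly when $h$ and $N$ extend to an $\mathfrak{sl}_2$-triple. Equivalently, $\varphi$ is unitary and $\mathfrak g_y$ is pure. In that case $[\mathfrak v_0,N]=\mathfrak v_{-1}$, so all pure $N$ are conjugate under the centralizer of $\varphi$. We call $\varphi$ *discrete* if it has a pure $N$ whose centralizer in $\mathfrak v_0$ is zero.

Let $Z_\varphi\subset Z^1$ be the fibre over $\varphi$. On each infinitesimal neighbourhood of $Z_\varphi$, the bundles $V\otimes\mathcal O$ are graded by weights. If $A\in\mathcal C_\varphi$, then $R(A,X)$ is a module over one such neighbourhood.

Suppose that $\varphi$ has a pure $N$. Put $d_w=\sum_{v\ge w}\dim\mathfrak g_{(-v)}$ and
$$V_0=\bigotimes_{w>0}\Big(\bigwedge\nolimits^{d_w}\mathfrak g\Big)^{\otimes2},\qquad \mathcal L=\bigotimes_{w>0}(\det\mathfrak g_{(-w)})^{\otimes 2w},\qquad f=\bigotimes_{w>0}\det\big(N^w|\mathfrak g_{(w)}\big)^{\otimes w}.$$
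The line bundle $\mathcal L$ is the lowest weight part of $V_0$. The invariant section $f$ of $\mathcal L$ vanishes exactly at the impure points.

Let $\Theta$ be the lowest weight summand of $T_{V_0}$ on $\mathrm{Ind}\,\mathcal C_\varphi\subset\mathcal C$. Then $R(A,\Theta X)=\mathcal L\otimes R(A,X)$, and $f$ gives maps $A\to\Theta A$.

We say that $X\in\mathcal C$ is *pure at $\varphi$* if $\mathrm{Ext}^n(A,T_VX)$ is pure for all $A\in\mathcal C_\varphi$, $V$ and $n$. Pure representations are closed under kernels, cokernels and extensions. So it suffices to test this on generators $A$.

**Lemma 2.2.1.**

1. *If $\varphi$ has no pure $N$, then $X$ is pure at $\varphi$ if and only if $\mathrm{RHom}(A,X)=0$ for all $A\in\mathcal C_\varphi$.*
2. *Otherwise, $X$ is pure at $\varphi$ if and only if $f$ acts bijectively on $R(A,X)$ for all $A\in\mathcal C_\varphi$. It then suffices to test purity for $V=\mathfrak g$.*

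*Proof.* Replacing $A$ by its Hecke translates, we see that purity for $V$ means purity of all the $V\otimes R(A,X)$. This says that $R(A,X)$ is killed by tensoring with certain perfect complexes: the cones of $N^w$ on $V\otimes\mathcal O$, and the parts of non-integral weight. Such vanishing depends only on the union of the supports of these complexes [Nee92a]. That union is the locus where $V$ is impure. ∎

### 2.3. Hecke operators and Eisenstein series

For Borel subgroups the next statement is due to Hamann [Ham22]. The general case is announced in [HHS24], and we include the proof.

**Proposition 2.3.1.** *Write $V|_{{}^LM}=\bigoplus_k V_k$, where $T_{V_k}$ raises $2\rho_P(\nu)$ by $k$. Then $T_V\mathrm{Eis}_PA$ has a finite $W$-equivariant filtration with graded pieces $\mathrm{Eis}_PT_{V_k}A$.*

*Proof.* Take $A$ of slope $\nu$. By base change, $T_V\mathrm{Eis}_PA$ is a $!$-pushforward from the stack of $P$-bundles together with a modification $\mathscr E'$ of the induced $G$-bundle.

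At each geometric point the $P$-structure extends uniquely to $\mathscr E'$. The increase $k$ of $2\rho_P(\nu)$ stratifies the stack by parabolic semi-infinite orbits [FS21, §VI.3]. Each stratum is a union of components of the Hecke stack of $P$. Excision gives the filtration.

On the $k$-th stratum, first push forward along the map that remembers the $P$-structure on $\mathscr E'$ and the induced modification of $M$-bundles. This is the constant term functor of geometric Satake. It turns the kernel of $V$ into the kernel of $V_k$, shifted and twisted by $[-k](-k/2)$ [FS21, §VI.7, §IX.7.1]. By base change, the graded piece is
$$\mathfrak p_!\mathfrak q^*T_{V_k}(A\otimes\delta_P^{1/2})[-2\rho_P(\nu)-k](-k/2).$$
By (2.1), moving $\delta_P^{1/2}$ past $T_{V_k}$ cancels the Tate twist. ∎

## 3. The Lefschetz operator

**Soft preamble.** The degree 2 operator of derived Satake [BF08] governs temperedness in geometric Langlands [AG15]. Dat [Dat12] used such an operator on the Lubin–Tate tower. We compute its commutator with a second Hecke operator. The answer is a first order analogue of the structure studied by Beraldo [Ber19].

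**Technical preamble.** §3.1 constructs the operator, and §3.2 proves the commutation relation.

### 3.1. Construction

Let $\mathsf D=\mathrm{Div}^1$. It is proper and cohomologically smooth of dimension one. We view representations of $W^I$ as sheaves on $\mathsf D^I$, as in [FS21, §IX.1]. On $\mathsf D^2$, Tate twists refer to the first factor.

The line bundle $\mathcal O(y)|_x$ on $\mathsf D^2$ is trivialized away from the diagonal $\Delta$. Its Chern class with supports gives an isomorphism $\Lambda\simeq\Delta^!\Lambda(1)[2]$. Indeed, for fixed $x$ its canonical section is induced by the pro-étale map $\mathcal{BC}(\mathcal O(1))\to\mathbb A^1$ of evaluation at $x$. We write $\Delta_*$ for the resulting Gysin maps.

Let $\beta\in(M\otimes M')^W$ be a nondegenerate tensor. Then $\Delta_*\beta$ is the kernel of the isomorphism $H^*(W,M^*)\to H^*(W,M')$. By Poincaré–Tate duality,
$$\text{each component of }\Delta_*\beta\text{ in }H^a(W,M(1))\otimes H^{2-a}(W,M')\text{ is nondegenerate.}\tag{3.1}$$

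Let $\mathscr E$ be a $G$-bundle on the curve over $S$. Restricting its adjoint bundle to the universal divisor gives a class
$$\mathrm{ch}_2(\mathrm{ad}\,\mathscr E)\in H^4(S\times\mathsf D,\Lambda(2)).$$
A modification at $x:S\to\mathsf D$ identifies two such bundles away from the graph $\Gamma_x$. The difference of their classes therefore has a canonical lift
$$l\in H^4_{\Gamma_x}(S\times\mathsf D,\Lambda(2))=H^2(S,\Lambda(1)).$$
To construct it, glue two copies of $S\times\mathsf D$ away from $\Gamma_x$ and take $\mathrm{ch}_2$ of the glued bundle. Gluing three copies shows that $l$ is additive under composition of modifications at $x$.

Cup product with $l$ on the Hecke stack defines a $W$-equivariant transformation $L_V:T_V\to T_V(1)[2]$. It is natural in $V$ and satisfies
$$L_{V\otimes V'}=L_VT_{V'}+T_VL_{V'}.\tag{3.2}$$

### 3.2. The commutation relation

**Proposition 3.2.1.** *Fix a connected component of $\mathrm{Bun}_G$, and let $V,V'$ be of adjoint type. There is $\Omega\in\mathrm{End}_{{}^LG}(V\otimes V')$ such that*
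$$L_VT_{V'}-T_{V'}L_V=\Delta_*\Omega$$
*as $W^2$-equivariant maps $T_{V\boxtimes V'}\to T_{V\boxtimes V'}(1)[2]$. This identity comes from an identity between maps of kernels. For $V=V'=\mathfrak g$, the bilinear form*
$$\beta(a,a')=\mathrm{tr}\big(\Omega\circ(\mathrm{ad}\,a\otimes\mathrm{ad}\,a')\big)$$
*on $\mathfrak g$ is nondegenerate.*

*Proof.* Let $\mathcal K$ be the kernel of $V\boxtimes V'$ on the Hecke stack with legs $x,y$. It is a pushforward from each of the two convolution stacks, which correspond to the two orders of the legs. The class $l$ of the step at $x$ gives two maps $l',l'':\mathcal K\to\mathcal K(1)[2]$.

Away from $\Delta$, both convolution stacks equal the Hecke stack. There both classes are the $\Gamma_x$-component of the localized class of the total modification. Hence $l'-l''$ factors through $\Delta_*\Delta^!\mathcal K(1)[2]$.

Since $\mathcal K$ is ULA over $\mathsf D^2$, we have $\Delta^!\mathcal K(1)[2]=\Delta^*\mathcal K$. So $l'-l''=\Delta_*\Omega$ for some $\Omega\in\mathrm{End}(\Delta^*\mathcal K)$. The sheaf $\Delta^*\mathcal K$ is the kernel of $V\otimes V'$, and it is perverse relative to $\mathrm{Bun}_G\times\mathsf D$. By geometric Satake, its relative endomorphisms form the local system $\mathrm{End}_{\hat G}(V\otimes V')$. Thus $\Omega\in\mathrm{End}_{{}^LG}(V\otimes V')$.

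Now let $V=V'=\mathfrak g$, and fix a Borel pair $T\subset B$. Our component contains a bundle induced from $T$. Restrict to the Grassmannian over this bundle, apply the constant term for $B$, and push forward to $\mathsf D^2$. This sends $\mathcal K$ to $\bigoplus V_\lambda\boxtimes V'_\mu$, up to Tate twists and even shifts.

The semi-infinite orbits in the first convolution space filter this object, with these summands as graded pieces. The map $l'$ preserves the filtration. On the piece $(\lambda,\mu)$ it acts through its restriction to the corresponding $T$-fixed point. The same holds for $l''$ and the second convolution space.

We compare the two restrictions over a Galois splitting field $E'$. A modification of type $\lambda$ at $x$ of a $T$-bundle with root bundles $\mathscr L_\alpha$ has
$$l=\sum_\alpha\alpha(\lambda)\,c_1(\mathscr L_\alpha|_x)+(\text{a term independent of the bundle}).$$
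Modifying first by $\mu$ at $y$ twists $\mathscr L_\alpha$ by the divisor $\sum_\gamma\alpha(\gamma\mu)\,\gamma y$, where $\gamma\in\mathrm{Gal}(E'/E)$. So, up to a global sign, $l'-l''$ restricts to
$$\sum_\gamma(\lambda,\gamma\mu)\,[x=\gamma y],\qquad\text{where }(\lambda,\mu)=\sum_\alpha\alpha(\lambda)\alpha(\mu).$$

Let $a\neq0$ be a rational, Galois invariant element of the Cartan subalgebra of $\mathfrak g$. Put $\tilde a=\sum_\lambda\lambda(a)\lambda$, summed over the roots of $\mathfrak g$. Compose the identity $l'-l''=\Delta_*\Omega$ with $a\otimes a$ and take traces. We get
$$\beta(a,a)[\Delta]=\pm(\tilde a,\tilde a)[\Delta].$$
Here $[\Delta]\ne0$ by (3.1), and $(\tilde a,\tilde a)>0$. The radical of $\beta$ is a Galois stable ideal of $\mathfrak g$, and every nonzero such ideal contains an element $a$ of this kind. So the radical is zero. ∎

## 4. Artin vanishing

**Soft preamble.** Local Shimura varieties are conjectured to be Stein [Han20]; see [Yan26] for a recent case. General shtuka spaces are not rigid spaces, but they have many functions, and this suffices for a vanishing theorem.

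**Technical preamble.** §4.1 adapts the bumping method of Andreotti–Grauert [AG62]. §4.2 applies it to shtukas.

### 4.1. A local-to-global lemma

Let $C$ be the completed algebraic closure of $E$. Let $Y$ be a spatial diamond that is proper over $C$. Points and neighbourhoods refer to its compact Hausdorff Berkovich space [Sch17, §13], whose closed subsets define closed subdiamonds. A *function* is a map $Y\to\mathbb A^1_C$. A *Laurent subset* is a closed subset defined by finitely many conditions $|F|\le r$ or $|F|\ge r$, with $F$ a function and $r>0$. Cohomology has coefficients $\mathbb F_\ell$.

**Lemma 4.1.1.** *Assume that absolute values of functions separate the points of $Y$. Let $Z$ be the zero locus of finitely many functions $u_a$. Assume that each point outside $Z$ has an open neighbourhood $O$ such that every Laurent subset contained in $O$ has no cohomology above degree $d$. Then $H^i(Y,Z)=0$ for $i>d+1$.*

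*Proof.* Put $u=\max_a|u_a|$ and fix $\epsilon>0$. Call a set *small* if it is empty or lies in one of the neighbourhoods $O$.

We claim that there are functions $F_1,\dots,F_n$ such that, for every $I\subset\{1,\dots,n\}$, the set
$$Y_I=\{u\ge\epsilon,\quad |F_i|\ge\tfrac12\text{ for }i\in I,\quad |F_i|\le2\text{ for }i\notin I\}$$
is small. If not, compactness lets us choose one of the two inequalities for every function so that their common solution set in $\{u\ge\epsilon\}$ is not small. But that set has at most one point, since we may scale functions and take powers.

Put $F_I=\prod_{i\in I}F_i$ and $\psi=\max_I|F_I|=\prod_i\max(1,|F_i|)$. Choose $m$ with $\psi\le2^m$, and put $r_0=(2\epsilon)^m$. The functions $g_{a,I}=u_a^mF_I$ satisfy $\max|g_{a,I}|=u^m\psi$.

Impose on each $|g_{a,I}|$ the bound $2^kr_0$, with $k$ so large that this defines all of $Y$. Halve the bounds one at a time, always choosing a largest one, until they all equal $r_0$. Each step replaces a Laurent set $Y_1$ by $Y_2=Y_1\cap\{|g_{a,I}|\le r/2\}$, where $u^m\psi\le r$ on $Y_1$.

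On $Y_3=Y_1\cap\{|g_{a,I}|\ge r/2\}$ we have $|F_I|\ge\psi/2$ and $u^m\psi\ge r_0$. Hence $Y_3\subset Y_I$ is small. By excision,
$$H^i(Y_1,Y_2)=H^i(Y_3,Y_3\cap Y_2)=0\qquad(i>d+1).$$
So $H^i(Y,\{u^m\psi\le r_0\})=0$ for $i>d+1$. The set $\{u^m\psi\le r_0\}$ is a neighbourhood of $Z$ contained in $\{u\le2\epsilon\}$. Let $\epsilon\to0$ and use continuity of cohomology [Sch17, Proposition 14.9]. ∎

### 4.2. Shtuka spaces

**Theorem 4.2.1.** *Let $b,b'$ be basic, $V\in\mathrm{Rep}(\hat G)$, and $K\subset G_b(E)$ open and pro-$p$. Then*
$$i_{b'}^*T_Vi_{b!}\,\text{c-Ind}_K\Lambda\in D^{\ge0}.$$
*The same holds for $\text{c-Ind}_{K\Gamma_0}\omega$, where $\Gamma_0\subset A_G(E)$ is a cocompact free discrete subgroup and $\omega$ is a character of $\Gamma_0$.*

*Proof.* For the first claim it suffices to prove the bound $D^{\ge-2}$ for all groups. Applying that bound to $G^n$ and using the Künneth formula then gives $D^{\ge0}$. We may take $V$ irreducible, with kernel $\mathcal K$ supported on $\mathrm{Gr}_{\le\mu}$, and we may shrink $K$.

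Let $x$ be the point of the curve over $C^\flat$ given by $C$. Let $\mathrm{Sht}$ be the space of modifications $\mathscr E_b\dashrightarrow\mathscr E_{b'}$ at $x$ bounded by $\mu$. The period map $\mathrm{Sht}/K\to\mathrm{Gr}_{\le\mu}$ is étale and partially proper. Our complex is
$$\varinjlim_UR\Gamma_c(U,\mathcal K_{\mathbb Z_\ell})\otimes\Lambda,$$
where $U$ runs over quasicompact opens of $\mathrm{Sht}/K$ and each term is $\ell$-complete before tensoring ([FS21, §IX.3], [HKW22]).

The Verdier dual of $\mathcal K_{\mathbb F_\ell}$ is perverse. It is therefore an extension of sheaves $j_{\lambda!}\mathbb F_\ell[n]$ with $n\ge d_\lambda=\dim\mathrm{Gr}_\lambda$. By duality and Nakayama's lemma, it suffices to show that
$$R\Gamma(U,j_{\lambda!}\mathbb F_\ell)\in D^{\le d_\lambda+2}\tag{4.1}$$
for a cofinal family of $U$.

*Step 1: functions.* Choose a closed embedding $G\subset\mathrm{SL}_n$. Then $\mathrm{Sht}$ is closed in $\mathcal{BC}(\mathscr H)$, where $\mathscr H$ is the bundle of homomorphisms between the two rank $n$ bundles with a pole of bounded order at $x$.

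Choose distinct classical points $y_j$ such that $\mathscr H(-\sum y_j)$ has negative slopes. This bundle has no sections, and its $H^1$ is separated [FS21, §II.3]. So evaluation at the $y_j$ is a closed immersion of $\mathrm{Sht}$ into a product of affine spaces over the corresponding untilts. Let $z_1,\dots,z_s$ be the coordinates.

For $K$ small, the sets $\{\max|z_i|\le r\}$ are $K$-stable. Their images are our opens $U$. Since our sheaves are overconvergent, we may replace $U$ by its closure $\overline U$ (see [GHILZ26, §4.4]).

Choose constants $c_i$ with $|c_i|>r$, and extract all $p$-power roots of the $z_i+c_i$. We get a pro-$p$ cover $Y\to\overline U$ that is closed in a perfectoid torus over $C^\flat$. Since $|F|=|F^\sharp|$, functions separate the points of $Y$. It suffices to prove (4.1) on $Y$.

Let $Y_\lambda\supset Z_\lambda$ be the preimages of $\mathrm{Gr}_{\le\lambda}$ and of its boundary. In a representation of regular highest weight, the pole order at $x$ drops exactly on the boundary. So $Z_\lambda$ is the zero locus of the entries of the leading coefficient, which are functions on $Y_\lambda$.

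The cell $\mathrm{Gr}_\lambda$ is covered by translates $O$ of its open Iwahori orbit. Put $d=d_\lambda$. By Lemma 4.1.1, it remains to show that a Laurent subset $Y'\subset Y_\lambda$ lying over such an $O$ has no cohomology above degree $d+1$.

*Step 2: charts.* Write $O=H_0/H_d$, where $H_0$ is the positive loop group of a maximal unipotent subgroup. Choose a subnormal series $H_0\supset\dots\supset H_d$ whose quotients are affine lines. Teichmüller representatives in root groups lift the map $\sharp:\tilde{\mathbb A}^1\to\mathbb A^1=H_{i-1}/H_i$ to $H_{i-1}$, where $\tilde{\mathbb A}^1$ is the perfectoid line.

Multiplying these lifts gives a map $\tilde{\mathbb A}^d\to O$ that is a composite of base changes of $\sharp$. Averaging over $\mathbb Z_p(1)$ at each stage shows that $H^*(Y')$ is a summand of $H^*(\tilde Y')$, where $\tilde Y'=Y'\times_O\tilde{\mathbb A}^d$. Functions still separate the points of $\tilde Y'$.

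The pullback of the period map to $\tilde{\mathbb A}^d$ is étale and partially proper. Over the closure of a rank one point, it is a disjoint union of finite étale covers. Each of these spreads out to an affinoid neighbourhood of that closure.

Now $\tilde Y'$ is cut out by Laurent conditions in a pro-finite-étale cover of an open part of this pullback. Hence its sufficiently small Laurent subsets are cofiltered limits of smooth affinoids of dimension $d$. These have no cohomology above degree $d$ ([Ber96], [BM21, Theorem 7.3]). Lemma 4.1.1 with $Z=\emptyset$ gives the required bound for $\tilde Y'$. This proves the first claim.

For the second, let $A'_G$ be the maximal split quotient torus of $G$. The shtuka space of $A'_G$ is an $A'_G(E)$-torsor. This gives a locally constant map $\mathrm{Sht}/K\to X_*(A'_G)$, equivariant for $\Gamma_0$, which acts freely on the target. So the cohomology groups above are free over $\Lambda[\Gamma_0]$, and tensoring with $\omega$ preserves the bound. ∎

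# Part II. The argument

## 5. Tempered sheaves

### 5.1. Casselman's condition

**Definition 5.1.1.** Let $A$ be a finite sheaf on $\mathrm{Bun}_M$ with central exponent $e$. The pair $(P,A)$ is *positive* if $e$ is positive somewhere on $\mathfrak a_P^+$. We allow $P=G$. Let $\mathcal N=\bigoplus\mathcal N_\varphi$ be the thick subcategory generated by $\mathrm{Eis}_PA$ for positive pairs. An arbitrary $X\in\mathcal C$ is *tempered* if it is right orthogonal to $\mathcal N$.

**Lemma 5.1.2.** *The category $\mathcal N$ is Hecke-stable. If $\varphi_M$ is a unitary parameter of $M$, then $\mathrm{Eis}_P\,\mathcal N_{M,\varphi_M}\subset\mathcal N$.*

*Proof.* The first claim follows from Proposition 2.3.1. For the second, let $(Q,A)$ be positive for $M$, with $e|_{\mathfrak a_M}=0$ and $e(a)>0$ for some $a\in\mathfrak a_Q^+$. Adding a large vector of $\mathfrak a_P^+$ to $a$ shows that $A$ is positive for the preimage of $Q$ in $P$. ∎

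**Proposition 5.1.3.** *If $\varphi$ is not unitary, then $\mathcal N_\varphi=\mathcal C_\varphi$. If $\varphi$ is unitary, then $\mathcal N_\varphi$ is generated by the following objects of $\mathcal C_\varphi$:*

- *$i_{b!}\sigma$ with $t(\sigma)>0$;*
- *$i_{b\sharp}\sigma$ with $t(\sigma)<0$;*
- *$i_{b!}I$ with $I$ a non-tempered standard module and $t(I)=0$.*

*In particular, Definitions 1.2.1 and 5.1.1 agree for ULA sheaves.*

The wall crossing below follows the inductions of [HHS24] and [Tak24], while keeping track of exponents.

*Proof.* The first claim is the case $P=G$ of the definition. Let $\varphi$ be unitary, and let $\mathcal N'$ be generated by the listed objects. Theorem 2.1.2 shows that $\mathcal N'\subset\mathcal N$. For $i_{b!}I$, add a large multiple of $\nu_b$ to a vector of the chamber on which the Langlands exponent is positive.

Every finite sheaf on $\mathrm{Bun}_M$ is built from sheaves $i_{b!}\sigma$, and these are Eisenstein series from basic strata. So $\mathcal N_\varphi$ is generated by $\mathrm{Eis}_P\sigma$, where $(P,\sigma)$ is positive and $\sigma$ is irreducible on a basic stratum of slope $\nu\in\mathfrak a_M$. We prove that $\mathrm{Eis}_P\sigma\in\mathcal N'$ by induction on $|\nu|$ and then on $\dim\mathfrak a_M$. Put $e=e(\sigma)$.

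Let $P$ and $P'$ be adjacent along a wall that meets $\{e>0\}$. Let $Q$, with Levi $M'$, be the parabolic of the wall. Then $\mathrm{Eis}_P\sigma$ and $\mathrm{Eis}_{P'}\sigma$ are $\mathrm{Eis}_Q$ of two finite sheaves on $\mathrm{Bun}_{M'}$, both positive for $Q$. There are two cases.

- If $\nu\notin\mathfrak a_{M'}$, the two sheaves are $i_{b!}\sigma$ and $i_{b\sharp}\sigma$. They differ by a finite sheaf on strata with slopes of smaller norm.
- If $\nu\in\mathfrak a_{M'}$, both are finite length representations on a basic stratum of $\mathrm{Bun}_{M'}$.

In both cases, induction shows that $\mathrm{Eis}_P\sigma\in\mathcal N'$ if and only if $\mathrm{Eis}_{P'}\sigma\in\mathcal N'$.

The chambers meeting the half-space $\{e>0\}$ are connected through such walls. So we may choose $P$ freely among them. If $e(\nu)\ge0$, choose one whose closure contains $\nu$. Otherwise, choose one whose closure contains $-\nu$. Then $\mathrm{Eis}_P\sigma$ is $i_{b!}\tau$ or $i_{b\sharp}\tau$ respectively, where $\tau$ is parabolically induced from $\sigma$ and $t(\tau)=e(\nu)$.

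If $e(\nu)\neq0$, we are done. If $e(\nu)=0$, then $\tau$ is left orthogonal to tempered representations. It is therefore built from non-tempered standard modules with $t=0$, by Theorem 2.1.3.

Finally, the stalks and costalks of a ULA sheaf are admissible, so they have finite length in each Bernstein block. The last claim follows by adjunction and Theorem 2.1.3. ∎

### 5.2. Tempered extensions

*Proof of Theorem 1.2.3(1).* Put $\varphi=\varphi_\pi$. List the non-basic points $b_1,b_2,\dots$ of the component of $b$ compatibly with the partial order. Start from $X_0=i_{b!}\pi$.

Given the ULA sheaf $X_{n-1}$, decompose the admissible complex $i_{b_n}^!X_{n-1}$ by Bernstein blocks and by the sign of $t$. Let $Y_n$ be the sum of the parts with $t>0$ and of the complexes $Y'$ that Theorem 2.1.3(2) attaches to the parts with $t=0$. Put
$$X_n=\mathrm{cone}(i_{b_n!}Y_n\to X_{n-1}).$$
This sheaf satisfies Definition 1.2.1 at $b_n$, and it agrees with $X_{n-1}$ on the open union of the earlier strata.

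So $\Xi_\pi=\varinjlim X_n$ is ULA and tempered, with stalk $\pi$ at $b$. The cone of $i_{b!}\pi\to\Xi_\pi$ lies in $\mathrm{Ind}\,\mathcal N_\varphi$, which gives the universal property. ∎

Let $\mathcal T_\varphi$ be the category of tempered objects of $\mathrm{Ind}\,\mathcal C_\varphi$. Localization gives a fully faithful functor $\mathcal C_\varphi/\mathcal N_\varphi\to\mathcal T_\varphi$ [Nee92b]. It sends $i_{b!}\pi$ to $\Xi_\pi$, and it commutes with Hecke operators and with $\Theta$.

### 5.3. Escape to infinity

**Proposition 5.3.1.** *Suppose that $\varphi$ has a pure $N$. For $A\in\mathcal N_\varphi$ and $b\in B(G)$, we have $i_b^*\Theta^jA=0$ for $j\gg0$.*

*Proof.* An exponent that vanishes on $\mathfrak a_G$ and is positive somewhere on a chamber is positive on one of its extremal rays. So we may take $A=\mathrm{Eis}_PA'$, where $P$ is maximal and the central exponent of $A'$ is a positive multiple of $\rho_P$.

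Let $h_Z\ne0$ be the component of $h$ in the centre of $\mathrm{Lie}\,\hat M$. It acts on $\mathcal L$ by
$$\sum_{w>0}2w\,\mathrm{tr}(h_Z|\mathfrak g_{(-w)})=-\mathrm{tr}(\mathrm{ad}\,h\ \mathrm{ad}\,h_Z)=-\mathrm{tr}\big((\mathrm{ad}\,h_Z)^2\big)<0.$$
This number is the average weight of the summand $(V_0)_k$ containing $\mathcal L$. By (2.2), $k>0$.

In Proposition 2.3.1, only this summand contributes to the lowest weight. Hence $\Theta^jA=\mathrm{Eis}_PA'_j$, where $2\rho_P(\nu)$ has increased by $jk$ on the support of $A'_j$. But $2\rho_P(\nu)$ is bounded above on the $P$-reductions of the fixed bundle $\mathscr E_b$. ∎

### 5.4. The discrete part

Let $\varphi$ be unitary. Let $\mathcal E_\varphi\subset\mathcal C_\varphi$ be generated by $\mathcal N_\varphi$ and by the $\mathrm{Eis}_PA$ with $P\neq G$ and $A$ of central exponent zero. It is Hecke-stable. Let $\mathcal D_\varphi\subset\mathcal T_\varphi$ be its right orthogonal.

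**Proposition 5.4.1.** *Restriction to the basic strata identifies $\mathcal D_\varphi$ with $\prod_\pi\mathrm{Ind}\langle\pi\rangle$, where $\pi$ runs through some set of square-integrable representations and $\langle\pi\rangle$ is the thick subcategory generated by $\pi$.*

*Proof.* Let $b$ be non-basic and $t(\sigma)=0$. Then $e(\sigma)$ is zero or takes both signs near $\pm\nu_b$. In either case $i_{b!}\sigma$ and $i_{b\sharp}\sigma$ lie in $\mathcal E_\varphi$.

So for $X,X'\in\mathcal D_\varphi$, we have $t>0$ on $i_b^*X$ and $t<0$ on $i_b^!X'$. Hence $\mathrm{RHom}(i_b^*X,i_b^!X')=0$, and restriction is fully faithful.

The basic stalks are orthogonal to non-tempered standard modules and to proper unitary inductions. By Theorem 2.1.3, the image is a localizing subcategory of the product of the $\mathrm{Ind}\langle\pi\rangle$ over all square-integrable $\pi$. Each factor is the category of locally unipotent complexes of representations of a lattice. It has no nonzero proper localizing subcategory [Nee92a]. ∎

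## 6. Rigidity

Throughout this section, $\varphi$ is unitary and $\mathcal D_\varphi\neq0$. Let $X_\pi\in\mathcal D_\varphi$ be the object with basic stalk $\pi$. The argument is in the spirit of Gabber's involutivity theorem.

### 6.1. A semisimple category

Let $\mathcal A$ be the algebra of polynomial functions on $X_*(A'_G)$, on which $A'_G(E)$ acts by translation. View it as a sheaf of algebras on $\mathrm{Bun}_{A'_G}$ and pull it back to $\mathrm{Bun}_G$. It removes the Ext groups coming from the centre: by Theorem 2.1.3(3),
$$\mathrm{RHom}(X_\pi,\mathcal A\otimes X_{\pi'})=\begin{cases}\Lambda&\pi=\pi',\\0&\pi\ne\pi'.\end{cases}\tag{6.1}$$

Let $\mathcal S$ be the thick subcategory of $\mathcal A$-modules generated by the $\mathcal A\otimes X_\pi$. It is a direct sum of copies of $\mathrm{Perf}(\Lambda)$. On $\langle X_\pi\rangle$, the functor $\mathcal A\otimes-$ forgets the action of the lattice.

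Kernels of adjoint type are supported on modifications that do not change the $A'_G$-bundle. So their Hecke operators act on $\mathcal S$, together with the Weil actions and Lefschetz operators, and Proposition 3.2.1 holds there. In the rest of this section all representations are of adjoint type.

### 6.2. The orbit of a simple object

Fix a simple object $X=\mathcal A\otimes X_\pi$, and put $R=\mathrm{Ext}^*_{\mathcal A}(X,T_{\mathcal O(\check G)}X)$. This is a graded algebra with a $\check G$-action, and
$$\mathrm{Ext}^*(T_VX,T_{V'}X)=(\mathrm{Hom}(V,V')\otimes R)^{\check G}.$$
We have $R^{\check G}=\Lambda$. Every nonzero map $X\to T_VX[n]$ has a left inverse, so $R$ has no nonzero proper $\check G$-stable graded ideal.

Suppose that a transformation $T_V\to T_V[n]$ commutes with all Hecke operators. Then its matrix coefficients are central in $R$, in the graded sense. This applies to the elements of $W$. It also applies to $L_V$, since $\Delta_*\Omega$ vanishes once the Weil actions are forgotten.

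By (3.2), the $L_V$ come from a single element of $\mathfrak g\otimes R^2$. We obtain a central homomorphism
$$\mathcal O\big(Z^1(W,\check G)\times\mathfrak g\big)\to R.$$
It is equivariant for $\check G\times\mathbb G_m$, where $\mathbb G_m$ acts through the grading. Call its image $B$. Only finitely many components of $Z^1(W,\check G)$ contribute, so $B$ is finitely generated.

**Lemma 6.2.1.** *The scheme $\mathrm{Spec}\,B$ is integral and has a dense $\check G\times\mathbb G_m$-orbit $\mathbb O$. The inclusion of $B$ extends to a central map $\mathcal O(\mathbb O)\to R$. For $z\in\mathbb O$:*

1. *The fibre functor $M\mapsto M_z$ is exact and faithful on graded equivariant $R$-modules.*
2. *The $\mathbb Z/2$-graded algebra $R_z$ has no nonzero odd central element.*

*Proof.* Every nonzero stable ideal of $B$ generates the unit ideal of $R$. So products of such ideals are nonzero. The minimal primes are stable because the group is connected. Hence $B$ is a domain.

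Let $u$ be a rational function whose ideal of denominators contains a nonzero stable ideal $I$. Write $1=\sum b_ir_i$ with $b_i\in I$. Then $\tilde u=\sum(b_iu)r_i$ is the unique element of $R$ with $b\tilde u=bu$ for all $b\in I$. By uniqueness, $u\mapsto\tilde u$ is an equivariant central embedding.

Since $R^{\check G}=\Lambda$, invariant rational functions are constant. Rosenlicht's theorem gives a dense orbit $\mathbb O$, and the construction of $\tilde u$ applies to all $u\in\mathcal O(\mathbb O)$.

Equivariant sheaves on $\mathbb O$ are flat, which gives exactness. If $M_z=0$, then each element of $M$ is killed by a power of the ideal of the boundary. That power generates $R$, so $M=0$.

Finally, the odd central elements generate a nil ideal of $R_z$ that is preserved by the stabilizer of $z$. It is the fibre of a proper stable graded ideal of $R$, so it is zero. ∎

Fix $z=(y,L)\in\mathbb O$. Since $L_V$ is $W$-equivariant, $L\in H^0(W,\mathfrak g_y(1))$.

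### 6.3. The stabilizer is finite

**Proposition 6.3.1.** *The map $\mathrm{ad}\,L:H^0(W,\mathfrak g_y)\to H^0(W,\mathfrak g_y(1))$ is bijective.*

*Proof.* Put $V=\mathfrak g$. An object of $\mathcal S$ with $W$-action is a sum of simple objects tensored with complexes of $W$-representations. Recall that $W$ has cohomological dimension 2.

*Step 1: two odd obstructions vanish.* Let $Y\in\mathcal S$. The obstruction to splitting $T_VY$ equivariantly into its cohomology objects is a class
$$k_Y\in H^2\big(W,\mathrm{End}^{-1}(T_VY)\big).$$
Suppose it vanishes, and choose a splitting. Then $L_V=L_0+L_1+L_2$ with $L_a\in H^a(W,\mathrm{End}^{2-a}(T_VY)(1))$. Changing the splitting changes $L_1$ by $[s,L_0]$, for an arbitrary $s\in H^1(W,\mathrm{End}^{-1}(T_VY))$. Let $c_Y$ be the class of $L_1$ modulo these elements.

Both $k_Y$ and $c_Y$ are compatible with sums and shifts. Since $\mathcal S$ is semisimple, they are natural in $Y$. They are also compatible with every Hecke operator $T_U$. Indeed, $T_VT_UY\simeq T_UT_VY$ equivariantly for the copy of $W$ attached to $V$, and by Proposition 3.2.1 this isomorphism respects $L_V$ up to a term in $H^2(W,-)$.

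It follows that $k_X$ is a central invariant element of the $R$-bimodule $H^2(W,\mathrm{End}V\otimes R)$. The cohomology of $W$ is computed by a functorial three-term complex. So by Lemma 6.2.1(1), the fibre of this bimodule is $H^2(W,\mathrm{End}V_y)\otimes R_z$, and $k_X$ is detected there. Its coefficients in $R_z$ are odd and central, so $k_X=0$.

This holds for every simple object, so all $k_Y$ vanish. The same argument, applied to the cokernel of $\mathrm{ad}\,L_0$ on $H^1$, shows that all $c_Y$ vanish. For every simple $Y$ we now fix a splitting with $L_1=0$.

*Step 2: the commutation relation.* These splittings give two splittings of the $W^2$-object $T_{V\boxtimes V}X$, one for each order of the legs. Each of the two operators in Proposition 3.2.1, written in its own splitting, is a sum of external products with identity maps in the second leg. So it has Künneth components only in bidegrees $(0,0)$ and $(2,0)$.

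The two splittings differ by an automorphism $1+\sum s^{a,b}$, where $s^{a,b}$ has Künneth bidegree $(a,b)\neq(0,0)$. In bidegrees $(0,2)$ and $(1,1)$, Proposition 3.2.1 therefore reads
$$[L_0\otimes1,\ s^{a,b}]=\pm(\Delta_*\Omega)^{a,b}.$$

Pass to the fibre at $z$, and apply a linear form on $R_z$ that sends $1$ to $1$. In both legs, project $\mathrm{End}\,\mathfrak g\to\mathfrak g^*\cong\mathfrak g$ by $u\mapsto\mathrm{tr}(u\circ\mathrm{ad}(-))$. We find that, for $a=0,1$,
$$(\Delta_*\beta)^{a,2-a}\in(\mathrm{ad}\,L)\big(H^a(W,\mathfrak g_y)\big)\otimes H^{2-a}(W,\mathfrak g_y).$$
By (3.1), the map $\mathrm{ad}\,L:H^a(W,\mathfrak g_y)\to H^a(W,\mathfrak g_y(1))$ is surjective for $a=0,1$.

*Step 3: dimensions.* The two groups $H^1$ are dual, so $\mathrm{ad}\,L$ is injective on $H^1$. It preserves unramified classes, and the unramified part of $H^1(W,M)$ has dimension $\dim H^0(W,M)$. Hence
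$$\dim H^0(W,\mathfrak g_y)\le\dim H^0(W,\mathfrak g_y(1)).$$
So the surjection on $H^0$ is bijective. ∎

### 6.4. Periodicity

The last step uses the order of a relative invariant along a conormal variety, as in [SKKO80].

**Proposition 6.4.1.** *The parameter $\varphi$ is discrete. There is $m\ge0$ with $\Theta X_\pi\simeq X_\pi[2m]$. If $m=0$, then $N^w:(T_{\mathfrak g}X_\pi)_{(w)}\to(T_{\mathfrak g}X_\pi)_{(-w)}$ is an isomorphism for all $w\ge 0$.*

*Proof.* The logarithm of the unipotent part of Frobenius under $y$ commutes with $y$ and with $L$. By Proposition 6.3.1 it is zero. So we may take $y=(\varphi,N)$, projected to the adjoint group. Then $N\in\mathfrak v_{-1}$ and $L\in\mathfrak v_1$ commute, and they have no nonzero common centralizer in $\mathfrak v_0$.

Since $L$ lies in the image of $\mathrm{ad}\,L$ on $H^0$, the set $\mathbb O$ is a single $\check G$-orbit. Let $H$ be the centralizer of $\varphi$ in $\check G$, and let $\mathbb O'=H\cdot(N,L)$. Then $\dim\mathbb O'=\dim\mathfrak v_0$.

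The bracket $\mathfrak v_{-1}\times\mathfrak v_1\to\mathfrak v_0$ is submersive along $\mathbb O'$, because the cokernel of its differential is dual to the common centralizer. Consider
$$\mathcal W=\{(N',L',s)\in\mathfrak v_{-1}\times\mathfrak v_1\times\mathbb A^1:\ [L',N']=sh\}.$$
The map $s:\mathcal W\to\mathbb A^1$ is smooth along $\mathbb O'$, of relative dimension $2\dim\mathfrak v_1-\dim\mathfrak v_0$. So there are points with $s\ne0$. At each of them, $(s^{-1}L',h,N')$ is an $\mathfrak{sl}_2$-triple, and $N'$ is pure.

The theory of $\mathfrak{sl}_2$ gives $\dim\mathfrak v_1\le\dim\mathfrak v_0$. The dimension of $\mathbb O'$ forces equality. Hence $\varphi$ is discrete, and $\mathbb O'$ is open in $\{s=0\}$.

The function $f(N')$, with values in the line $\mathcal L$, has no zeros where $s\ne0$. Near $\mathbb O'$ we can therefore write $f=s^mg$, with $m\ge0$ and $g$ nowhere zero. The restriction of $g$ to $\mathbb O'$ is $H$-equivariant. Scaling $(L',s)$ shows that it is homogeneous of degree $-m$ in $L'$.

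Extend $g$ equivariantly to $\mathbb O$. By Lemma 6.2.1, it defines an element of
$$(V_0\otimes R^{-2m})^{\check G}=\mathrm{Hom}(X,T_{V_0}X[-2m]).$$
This is an isomorphism onto $\Theta X[-2m]$, with inverse given by $g^{-1}$. So $\Theta X_\pi$ is built from $X_\pi$, and its basic stalk has length one and lies in degree $-2m$. That is, $\Theta X_\pi\simeq X_\pi[2m]$.

If $m=0$, then $f(N)\neq0$, so $\mathfrak g_y$ is pure. By Lemma 6.2.1(1), the maps $N^w$ are isomorphisms for $T_{\mathfrak g}X$. Since $\mathcal A\otimes-$ is conservative, the same holds for $T_{\mathfrak g}X_\pi$. ∎

## 7. Proof of the main theorem

**Theorem 7.0.1.** *Let $\varphi$ be a semisimple parameter. An object $X\in\mathcal C$ is right orthogonal to $\mathcal N_\varphi$ if and only if it is pure at $\varphi$.*

If $\varphi$ is not unitary, this is Lemma 2.2.1(1). So assume that $\varphi$ is unitary.

### 7.1. Pure implies tempered

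Let $X$ be pure at $\varphi$, and let $A\in\mathcal N_\varphi$. By Lemma 2.2.1, we may assume that $\varphi$ has a pure $N$.

The sheaf $A$ is extended by zero from a quasicompact open. So Proposition 5.3.1 gives $\mathrm{Hom}(A,\Theta^jA)=0$ for $j\gg0$. Thus $f^j$ kills the identity of $A$, and hence it kills $R(A,X)$. As $f$ acts bijectively, $R(A,X)=0$.

### 7.2. Tempered implies pure

We use induction on the semisimple rank. Let $X$ be right orthogonal to $\mathcal N_\varphi$.

*Case 1: $\mathcal D_\varphi=0$.* Then $\mathcal C_\varphi=\mathcal E_\varphi$, and it suffices to test purity on the generators of $\mathcal E_\varphi$. For generators in $\mathcal N_\varphi$, the Ext groups vanish.

The other generators are $\mathrm{Eis}_PA$, with $P\ne G$ and $A\in\mathcal C_{M,\varphi_M}$ for a unitary $\varphi_M$. By Proposition 2.3.1, $\mathrm{RHom}(T_V\mathrm{Eis}_PA,X)$ has a finite equivariant filtration with pieces $\mathrm{RHom}(T_{V_k}A,\mathrm{CT}_PX)$. By Lemma 5.1.2, $\mathrm{CT}_PX$ is orthogonal to $\mathcal N_{M,\varphi_M}$. So these pieces have pure cohomology by induction.

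*Case 2: $\mathcal D_\varphi\ne0$.* By Proposition 6.4.1, $\varphi$ is discrete. We first show that, for every discrete $\varphi$,
$$\mathcal E_\varphi=\mathcal N_\varphi,\qquad\text{and hence}\qquad\mathcal D_\varphi=\mathcal T_\varphi,\quad X_\pi=\Xi_\pi.\tag{7.1}$$

Let $\varphi_M$ be a unitary parameter of a proper Levi inducing $\varphi$. It has no pure $N$, since the centre of ${}^LM$ would centralize it. By induction and Lemma 2.2.1(1), the categories $\mathcal N_{M,\varphi_M}$ and $\mathcal C_{M,\varphi_M}$ have the same right orthogonal, so they are equal. Lemma 5.1.2 now gives (7.1).

We claim that $m=0$ in Proposition 6.4.1, for every $\pi$. Suppose that $m>0$, and put $Y=i_{b!}\pi$. Then $\Theta Y\simeq Y[2m]$ in $\mathcal C_\varphi/\mathcal N_\varphi$. So these two objects are joined by a roof whose cones lie in $\mathcal N_\varphi$. By Proposition 5.3.1, there is $j_0$ such that
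$$i_b^*\Theta^{j+1}Y\simeq(i_b^*\Theta^jY)[2m]\qquad(j\ge j_0).$$

On the other hand, $\Theta^j$ is a summand of a Hecke operator, and $\pi$ has finite projective dimension. By Theorem 4.2.1, the complexes $i_b^*\Theta^jY$ are bounded below uniformly in $j$. Hence $i_b^*\Theta^{j_0}Y=0$. So $\Theta^{j_0}Y$ is a finite extension of shifts of sheaves $i_{b'!}\sigma$ with $b'$ non-basic.

We rule this out with the Euler characteristic
$$\chi(A)=\sum_n(-1)^n\dim\mathrm{Ext}^n(A,\mathcal A\otimes\Xi_\pi).$$
Since $\Theta^{j_0}Y$ localizes to $\Xi_\pi[2mj_0]$, formula (6.1) gives $\chi(\Theta^{j_0}Y)=1$.

Now let $b'$ be non-basic. Let $H^\circ\subset G_{b'}(E)$ be the common kernel of the unramified characters, with quotient lattice $\Gamma'$. Then
$$\mathrm{RHom}(i_{b'!}\sigma,\mathcal A\otimes\Xi_\pi)=R\Gamma\big(\Gamma',\ \mathrm{RHom}_{H^\circ}(\sigma,i_{b'}^!\Xi_\pi)\otimes\mathcal A\big).$$
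The inner $\mathrm{RHom}$ is finite-dimensional, because $\Xi_\pi$ is ULA.

Since $b'$ is non-basic, the kernel $\Gamma''$ of $\Gamma'\to X_*(A'_G)$ is a nonzero lattice. For a character $\eta$ of $\Gamma'$, the complex $R\Gamma(\Gamma',\eta\otimes\mathcal A)$ is $R\Gamma(\Gamma'',\Lambda)$ if $\eta=1$ and zero otherwise. In both cases its Euler characteristic is zero. Hence $\chi(i_{b'!}\sigma)=0$, and so $\chi(\Theta^{j_0}Y)=0$. This contradiction proves the claim.

By Proposition 6.4.1, the groups
$$\mathrm{Ext}^n(T_{\mathfrak g}i_{b!}\pi,X)=\mathrm{Ext}^n(T_{\mathfrak g}\Xi_\pi,X)$$
are therefore pure. By (7.1) and Proposition 5.4.1, the objects $i_{b!}\pi$ and $\mathcal N_\varphi$ generate $\mathcal C_\varphi$. Lemma 2.2.1(2) shows that $X$ is pure at $\varphi$. This proves Theorem 7.0.1. ∎

### 7.3. Passing to stalks

*Proof of Theorem 1.2.2.* Let $X$ be ULA. Purity of all the $H^n(i_b^*T_VX)^K$ is equivalent to purity of $\mathrm{Ext}^*(A,T_VX)$ for all compact $A$. By Theorem 7.0.1, it remains to see that finite $A$ suffice.

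Take $A=i_{b\sharp}\,\text{c-Ind}_K\Lambda$. The Bernstein centre acts on the $W$-complex $\mathrm{RHom}(A,T_VX)$ through a finite-dimensional quotient. Replace $A$ successively by the cones of high powers of generators of the kernel. We obtain a finite $A'$ such that a shift of $\mathrm{RHom}(A,T_VX)$ is an equivariant summand of $\mathrm{RHom}(A',T_VX)$. ∎

## 8. Properties and applications

### 8.1. Parameters and eigensheaves

*Proof of Theorem 1.2.3(2) and (3).* The sheaf $\Xi_\pi$ is pure at $\varphi_\pi$, and it receives a nonzero map from $i_{b!}\pi$. By Lemma 2.2.1(1), $\varphi_\pi$ has a pure $N$. Uniqueness was noted in §2.2.

Let $\mathbf R=\mathrm{RHom}(i_{b!}\pi,T_{\mathcal O(\hat G)}\Xi_\pi)$. This is a nonzero complex over the ring $\mathcal O$ of functions on a connected component of $Z^1$, and its cohomology has countable dimension.

Choose a prime $\mathfrak p$ maximal among those with $\mathbf R\otimes^{\mathbb L}\mathcal O/\mathfrak p\ne0$. Elements outside $\mathfrak p$ act invertibly on this complex. So the fraction field of $\mathcal O/\mathfrak p$ has countable dimension over the uncountable field $\Lambda$, and $\mathfrak p$ is a closed point $y$.

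The point $y$ lies over $\varphi_\pi$, and it is pure because $f$ acts bijectively on $H^*(\mathbf R)$. Let the skyscraper sheaf at $y$ act on $\Xi_\pi$ through the spectral action. This gives an eigensheaf $\mathcal F$ with eigenvalue $y$, and
$$\mathrm{RHom}(\pi,i_b^*\mathcal F)=\mathbf R\otimes^{\mathbb L}\mathcal O/\mathfrak p\neq0.\qquad∎$$

### 8.2. Discrete parameters

*Proof of Theorem 1.2.4.* Part (1) follows from (7.1) and Proposition 5.4.1. These also show that restriction to the basic strata identifies $\mathcal T_\varphi$ with $\prod_{\pi\in\Pi_\phi}\mathrm{Ind}\langle\pi\rangle$. We give it the standard $t$-structure of the right side.

*Step 1: Hecke operators are exact.* Fix $\pi\in\Pi_\phi$. Choose $\mathcal P=\text{c-Ind}_{K\Gamma_0}\omega$ as in Theorem 4.2.1, with $\mathrm{Hom}(\mathcal P,\pi)\ne0$. Form the Koszul complex of $\mathcal P$, in nonnegative degrees, on generators of the maximal ideal of the Bernstein centre at $\pi$. Let $A\in\mathcal C_\varphi$ be its extension by zero. The basic stalks of all $T_VA$ lie in $D^{\ge0}$.

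By Theorem 7.0.1 and Lemma 2.2.1, the image of $A$ in $\mathcal T_\varphi$ is
$$A'=\varinjlim\big(A\xrightarrow{f}\Theta A\xrightarrow{f}\Theta^2A\to\cdots\big).$$
Hence $T_VA'\in\mathcal T_\varphi^{\ge0}$ for all $V$.

We have $\mathrm{Hom}(A',\mathcal A\otimes\Xi_\pi)=\pi^K\neq0$. By (6.1), the summand $A''$ of $A'$ in $\langle\Xi_\pi\rangle$ has lowest cohomology in degree 0. So there is a map $\Xi_\pi\to A''$ whose cone is an extension of objects $\Xi_\pi[-i]$ with $i\ge0$. It follows that the lowest cohomology of $T_V\Xi_\pi$ injects into that of $T_VA''$.

Thus every $T_V$ is left exact. By adjunction, every $T_V$ is exact.

*Step 2: multiplicities.* The group $\Gamma_0$ acts on $T_V\Xi_\pi$ through $\omega$, so its basic stalks are semisimple. Hence
$$T_V\Xi_\pi\simeq\bigoplus_{\pi'}\Xi_{\pi'}\boxtimes(V\otimes R_{\pi'})^{\hat G},\qquad R_{\pi'}=R^0(i_{b'!}\pi',\Xi_\pi).$$

By Schur's lemma, $R_{\pi'}$ is a module on $Z_\varphi$, and $f$ acts bijectively on it. So it is an equivariant sheaf on the pure locus of $Z_\varphi$.

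Since $\phi$ is discrete, that locus is set-theoretically the orbit $\hat G/S_\phi$. It is also reduced. Indeed, the cohomology of $W$ in the adjoint representation comes from the centre, so $Z^1$ is smooth along the orbit and the normal directions are the unramified central twists. Invariant functions detect these directions.

So $R_{\pi'}$ is induced from a representation $\delta_{\pi,\pi'}^*$ of $S_\phi$, and
$$(V\otimes R_{\pi'})^{\hat G}=\mathrm{Hom}_{S_\phi}(\delta_{\pi,\pi'},V\circ\phi).$$
This representation has finite multiplicities. The finite index subgroup $Z(\hat G)^W$ acts on it by one character, determined by the components of $b$ and $b'$. It is therefore finite-dimensional. This proves (2).

*Step 3: the eigensheaf.* Let the skyscraper sheaf at $\phi$ act on $\Xi_\pi$, and take $H^0$ in $\mathcal T_\varphi$. By Step 1, this is an eigensheaf with eigenvalue $\phi$. By Step 2, it is the sum of the $\Xi_{\pi'}$ tensored with the fibres of $R_{\pi'}$ at $\phi$. These fibres are the $\delta^*_{\pi,\pi'}$, which proves (3). ∎
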